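# KPZ scaling limit of the stochastic box-ball system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stochastic box-ball system (SBBS) with infinite carrier capacity belongs to the Kardar–Parisi–Zhang (KPZ) universality class. For every fixed failure probability and every flat initial configuration of subcritical density, its height function converges under 1:2:3 scaling to the flat KPZ fixed point. In particular, the height at a fixed site has GOE Tracy–Widom fluctuations of order $t^{1/3}$, which answers a question of Keating, Kim, Loeser and Lyu. SBBS is not monotone, no exact formulas are known for it, and the initial state is singular with respect to equilibrium. The proof has two parts. A relative entropy inequality weighted by the exponential of the height gives tightness and bounds the entropy produced in a KPZ window. We then show that this entropy is produced at places which geodesics of a comparison model do not feel.

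## 1. Introduction

### 1.1. The stochastic box-ball system

In the box-ball system of Takahashi and Satsuma [TS], a carrier passes along a row of boxes once per time step. It picks up every ball it meets and, while loaded, leaves a ball in every empty box. Keating, Kim, Loeser and Lyu [KKLL] let each pick-up fail with probability $\varepsilon$ and found the diffusive limit for finitely many balls. They asked whether the model is in the KPZ class, and specifically whether it has $t^{1/3}$ fluctuations when started from the even integers [KKLL, §3.6].

We also let each drop fail with probability $\varepsilon'$, as proposed in [KKLL, §3.5]. Fix $\varepsilon,\varepsilon'\in[0,1)$, not both zero. To each $(x,t)$ attach independent Bernoulli *coins* $\omega^\pm$ with means $1-\varepsilon$ and $1-\varepsilon'$. The configuration $\eta_t\in\{0,1\}^{\mathbb Z}$ and the carrier load $\Gamma_t$ evolve by
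$$\iota_t(x)=\eta_t(x)\omega^+-(1-\eta_t(x))\omega^-,\qquad \Gamma_t(x)=\sup_{y\le x}\sum_{y<i\le x}\iota_t(i),$$
$$\eta_{t+1}(x)=\eta_t(x)+\Gamma_t(x-1)-\Gamma_t(x).$$
The height function satisfies $H_t(x)-H_t(x-1)=\eta_t(x)$ and $H_{t+1}=H_t-\Gamma_t$.

The original model, with $\varepsilon'=0$, is not monotone. An isolated block of $n$ balls fills the next box with probability $1-\varepsilon^n$ if that box starts empty. If it starts full, it ends full only with probability $\varepsilon$.

### 1.2. SBBS and first passage percolation

Put $\vartheta=\varepsilon+\varepsilon'-1\in(-1,1)$ and $\rho_c=(1-\varepsilon')/(1-\vartheta)$. Unless box and carrier are both empty, a box with content $\xi$ is left full with probability
$$\rho_c+\vartheta(\xi-\rho_c).\tag{1.1}$$
For $0<\rho<\rho_c$ define
$$j=\frac{(1-\rho_c)\rho}{\rho_c-\rho},\qquad r=\frac j{1+j},\qquad \chi=\rho(1-\rho),\qquad V=\frac{dj}{d\rho}=\frac{j(1+j)}\chi .$$
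Let $\mu$ be the product law under which boxes are Bernoulli$(\rho)$ and loads have law $(1-r)r^n$. Under $\mu$, given that a box and the carrier hold $m\ge1$ balls together, the box is full with probability $\rho_c$. Thus (1.1) preserves $\mu$ for every $\vartheta$.

At $\vartheta=0$ the heights are passage times in the Seppäläinen–Johansson model [Se], which is monotone and exactly solvable. The original SBBS has $\vartheta=\varepsilon-1$.

### 1.3. Overview of main results

Theorem 2.1 says that $\vartheta$ does not affect the scaling limit. We first prove tail bounds on the scale $t^{1/3}$ (Theorem 2.3). The same estimates show that only $O(1)$ entropy is produced in a space-time window of size $T^{2/3}\times T$.

The marginals of SBBS in such a window are therefore those of first passage percolation with biased weights, where the bias has bounded entropy. A bias of this size could still change the limit. We show that it does not, because it is concentrated on local environments that carry almost none of the variance of a passage time.

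### 1.4. Related work

The KPZ fixed point and the directed landscape were constructed in [MQR, DOV]. Convergence to them is known for several solvable models [DV, ACH]. Flat PushTASEP, the $\varepsilon\nearrow1$ limit of SBBS, was solved in [BF]. Without exact formulas, the exponent $1/3$ has been proved for certain monotone systems in equilibrium [BKS, LNS], and the KPZ equation has been derived under weak asymmetry [Ya]. We know of no earlier proof of convergence to the KPZ fixed point, or of the exponent $1/3$, from deterministic data for a fixed model that has neither monotonicity nor exact formulas.

Several of our ideas have antecedents.

- Relative entropy was brought to hydrodynamics by Yau [Y].
- Testing an entropy inequality against a function of the height is the method of De Lellis, Otto and Westdickenberg [DOW] for Burgers' equation. Section 4 gives a microscopic version.
- Comparison with a solvable model through Dirichlet forms and the location of a maximizer was introduced by Quastel and Sarkar [QS].
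- Representing a flow of marginals by a finite-entropy drift goes back to Nelson and Föllmer [F].
- The crossing comparisons in Section 6 follow [BCS], and Lemma 6.4 is a version of the cone estimates in [DW].

### 1.5. Organization

Section 2 states the results and Section 3 lists open problems. Section 4 proves the weighted entropy inequality, and Section 5 deduces Theorem 2.3. Section 6 concerns first passage percolation alone. Section 7 proves Theorem 2.1.

## 2. Statement of main results

Fix $\rho\in(0,\rho_c)$ and $C_0<\infty$. The initial configuration is deterministic and *flat*, meaning that $|H_0(x)-\rho x|\le C_0$ for all $x$. It may depend on the scaling parameter $T$. By induction on $t$ and the law of large numbers, $\Gamma_t(x)$ is almost surely finite and $o(|x|)$, so the dynamics is well defined. Set
$$h_t(x)=\rho x-jt-H_t(x),\qquad a_T=\Big(\frac{V\chi^2T}{\rho_c-\rho}\Big)^{1/3},\qquad b_T=\frac{2a_T^2}{\chi},$$
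$$\mathfrak h_T(y,s)=a_T^{-1}\,h_{sT}(VsT+b_Ty),$$
with bilinear interpolation. Let $\mathcal L$ be the directed landscape. Unless indicated otherwise, constants $C,c>0$ depend only on $\varepsilon,\varepsilon',\rho,C_0$.

### 2.1. KPZ scaling limit

**Theorem 2.1 (SBBS converges to the KPZ fixed point).** As $T\to\infty$,
$$\mathfrak h_T(y,s)\Rightarrow\sup_{z\in\mathbb R}\mathcal L(z,0;y,s),$$
in law for the topology of locally uniform convergence on $\mathbb R\times(0,\infty)$. All one-point moments converge.

At a fixed time the limit is a rescaled Airy$_1$ process. At $s=1$ its one-point law is $F_{\rm GOE}(2^{2/3}\,\cdot)$ [MQR]. Translating the initial configuration gives the answer to the question in [KKLL].

**Corollary 2.2 (Tracy–Widom fluctuations).** Let $\varepsilon'=0$ and $\varepsilon\in(0,1)$, and start with balls on the even integers. If $\mathcal J_t$ is the number of balls that cross a fixed bond in the first $t$ steps, then
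$$\mathbb P\Big(\mathcal J_t\le\frac{1-\varepsilon}{\varepsilon}\,t+\frac{((1-\varepsilon)(2-\varepsilon)t)^{1/3}}{2\varepsilon}\,u\Big)\longrightarrow F_{\rm GOE}(u).$$

### 2.2. Tail bounds

**Theorem 2.3 (Tails and tightness).** For $1\le K\le T^{1/100}$,
$$\mathbb P\Big(\max_{T/2\le t\le T,\ |x-Vt|\le T^{2/3}}|h_t(x)|>KT^{1/3}\Big)\le Ce^{-cK^{3/2}}.$$
The family $(\mathfrak h_T)$ is tight, and each one-point moment is bounded in $T$.

The proof of Theorem 2.3 uses no solvable model. Theorem 2.1 uses two results on the directed landscape, stated in Section 6.1.

## 3. Open problems

**Finite capacity.** For capacities $2\le c<\infty$ the flux need not be convex, and our proof does not cover these models.

**Large solitons.** Proposition 4.3 needs the loads to be small compared with the height scale. The fluctuations produced by one macroscopic block of balls remain open.

## 4. A weighted entropy inequality

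### 4.1. Vertices, paths and conditioning

Fix a large $T$ and consider the vertices $v=(x,t)$ with $|x|\le T^{10}$ and $0\le t\le T$. The vertex $v$ has inputs $\Gamma=\Gamma_t(x-1)$ and $\xi=\eta_t(x)$, outputs $\xi'=\eta_{t+1}(x)$ and $\Gamma'=\Gamma_t(x)$, and *mass* $M=\Gamma+\xi=\xi'+\Gamma'$. Heights sit on its four faces
$$SW=(x-1,t),\quad SE=(x,t),\quad NW=(x-1,t+1),\quad NE=(x,t+1).$$

Update the vertices in any order in which $(x,t)$ precedes $(x+1,t)$ and $(x,t+1)$. This moves a down-right path of faces across the rectangle. Let $\gamma_v$ be the path just before $v$ is updated. The update replaces $SW$ by $NE$. Horizontal edges of a path carry box contents, and vertical edges carry loads. *All bounds in Sections 4 and 5 are uniform in the order.*

Let $Q=\mathbb P(\cdot\mid E)$ for an event $E$. Let $c_v$ be the mean relative entropy, with respect to their original law, of the $Q$-law of the coins at $v$ given the earlier coins and those left of the rectangle. The chain rule gives
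$$\sum_vc_v\le\log(1/\mathbb P(E)).\tag{4.1}$$
Write $\mathrm{kl}(p\|p')$ for the relative entropy of two Bernoulli laws.

**Lemma 4.1.** Let $\mathcal A$ be generated by heights on $\gamma_v$ that include $NW$ and $SE$ but not $SW$. On $\{M\ge1\}$ put $u^*=Q(\xi=1|\mathcal A)-\rho_c$ and $u=Q(\xi'=1|\mathcal A)-\rho_c$. Otherwise put $u=u^*=0$. Then $\mathbb E_Q(u-\vartheta u^*)^2\le c_v$, and with $\vartheta_1=(1+|\vartheta|)/2$,
$$\mathrm{kl}(\rho_c+u\|\rho_c)\le\vartheta_1\,\mathrm{kl}(\rho_c+u^*\|\rho_c)+C(u-\vartheta u^*)^2 .$$

*Proof.* The first claim follows from (1.1) and Pinsker's inequality. The channel (1.1) preserves Bernoulli$(\rho_c)$, and it is a mixture of a bijection, with weight $|\vartheta|$, and a channel that ignores its input. By joint convexity, the second claim holds with the factor $|\vartheta|$ when $u=\vartheta u^*$. The general case follows by Taylor expansion near $u=u^*=0$ and by compactness elsewhere. ∎

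Encode a vertical edge $e$ by the bits $\mathbf 1_{e>n}$, $n\ge0$, so that a path is a starting height followed by a string of bits. The *entropy of a bit* is the relative entropy of its conditional $Q$-law, given everything before it on the path, with respect to its conditional $\mu$-law.

Consider a bit that comes after $v$ on the path. When $v$ is updated, the new conditioning is a function of the old conditioning and the coins at $v$. By Jensen's inequality, the mean entropy of the bit grows by at most its conditional mutual information with those coins. The same holds with a nonnegative weight that is measurable for both conditionings, if the error is multiplied by the supremum of the weight. By the chain rule,
$$\text{these mutual informations, summed over all later bits, are at most }c_v.\tag{4.2}$$

### 4.2. An inequality on a triangle

Parametrize the laws on three points as $(N(1-\pi),N\pi,q)$, where $N=1-q$. Define continuous functions on this triangle by
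$$A=N\,\mathrm{kl}(\pi\|\rho),\qquad B=\mathrm{kl}(q\|r),\qquad f=N(\pi-\rho),\qquad g=q-jN-Vf,$$
$$G=jA-\rho B+G_0,\qquad G_0=(N\pi+q)\,\mathrm{kl}\Big(\frac{N\pi}{N\pi+q}\Big\|\frac{\rho}{j+\rho}\Big).$$

**Lemma 4.2.** (i) We have $G\asymp g^2+f^4$ and
$$A+B+|g|\le CG^{1/2},\qquad |B-VA|\le CG^{3/4},\qquad A^2\le CNG,\qquad 1\le C(N+G).$$

(ii) There are $u_1,\delta_1,c>0$ and smooth functions $\kappa,\kappa_1$ on $[0,u_1]$, with $\kappa(0)=0$, $\kappa(u_1)>2+\max\mathrm{kl}(\cdot\|\rho)$ and $\kappa_1(u)=O(u^2)$, such that
$$uA-\kappa(u)(g+uN)+cu^2N\le(1-\delta_1)G+\kappa_1(u)f .$$

*Proof.* We first show that $G>0$ unless $(q,\pi)=(r,\rho)$. The argument works for arbitrary $\rho\in(0,1)$ and $j>0$.

At $q=1$, $G=\log(1-\rho+\rho/r)-\rho\log(1/r)>0$. For $q<1$ put $J=q/N$. Then $G=N\Delta_j$, where
$$\Delta_j=(1-\rho)J\log\frac Jj+\rho(1+J)\log\frac{1+J}{1+j}+(1+j)\pi\log\frac\pi\rho+j(1-\pi)\log\frac{1-\pi}{1-\rho}-(J+\pi)\log\frac{J+\pi}{j+\rho}.$$
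Let $(U_1,U_2)$ equal $(\frac Jj,\frac{1-\pi}{1-\rho})$ with probability $\frac{j(1-\rho)}{j+\rho}$, and $(\frac{1+J}{1+j},\frac\pi\rho)$ otherwise. With $Z=\frac{J+\pi}{j+\rho}$ and $\varphi(x)=x\log x-x+1$, direct computation gives
$$\mathbb E(U_1-1)(U_2-1)=0,\qquad \mathbb E(U_1+U_2-2)=Z-1,\qquad \frac{\Delta_j}{j+\rho}=\mathbb E[\varphi(U_1)+\varphi(U_2)]-\varphi(Z).$$
The case $Z=1$ is clear. If $Z=0$, then $\Delta_j=-j\log(1-\rho)-\rho\log(1+j)>0$. Otherwise let $\theta=\log Z$ and $b=\theta/(Z-1)>0$, and consider
$$F(x_1,x_2)=\varphi(x_1)+\varphi(x_2)+b(x_1-1)(x_2-1)-\theta(x_1+x_2-2).$$
The points $(1,Z)$ and $(Z,1)$ are critical, with common value $\varphi(Z)-\theta(Z-1)$. The function $F_1(x)=\min_{x_2}F(x,x_2)$ has $F_1''=1/x-b^2e^{\theta-b(x-1)}$, which has at most two zeros. Hence $F_1'$ has exactly three zeros, all simple: $1$, $Z$, and one between them by Rolle's theorem. Since $F_1'(0+)=-\infty$, the two critical points are the only global minima of $F$.

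Taking the expectation of $F(U_1,U_2)$ gives $\Delta_j\ge0$. Equality forces both values of $(U_1,U_2)$ to lie in $\{(1,Z),(Z,1)\}$. Then $J=j$ or $\pi=\rho$, and each implies the other.

Near the zero, write $\pi=\rho+\chi\theta$ and $J=j+V\chi\theta+\bar g$, and put $k=2V(j+\rho)$. The expansion $\varphi(1+x)=x^2/2-x^3/6+x^4/12+\cdots$ gives
$$\Delta_j=\frac{\bar g^2}k-\frac\chi2\,\bar g\theta^2+\frac{k\chi^2}{12}\theta^4+o(\bar g^2+\theta^4).$$
This form is positive definite in $(\bar g,\theta^2)$. Both $VA/N$ and $B/N$ equal $V\chi\theta^2/2+O(|\theta|^3+|\theta\bar g|+\bar g^2)$. Part (i) follows by compactness.

For (ii), take $0\le u<j$. The function $\Delta_j-\Delta_{j-u}-u\,\mathrm{kl}(\pi\|\rho)$ is affine in $(J,\pi)$. It equals $\Delta_j(j-u,\rho)-\kappa(J-j+u)+\kappa_2(\pi-\rho)$, where
$$\kappa_2=\log\frac{j+\rho}{j+\rho-u},\qquad \kappa=(1-\rho)\log\frac j{j-u}+\rho\log\frac{1+j}{1+j-u}-\kappa_2 .$$
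Here $\kappa_2-V\kappa=O(u^2)$, and $\kappa\to\infty$ as $u\uparrow j$. Since $\Delta_{j-u}\ge0$ and $\Delta_j(j-u,\rho)\ge cu^2$,
$$G\ge uA-\kappa(g+uN)+cu^2N+(\kappa_2-V\kappa)f .$$
Restrict $u$ to a compact interval at whose right end $\kappa$ is large. Multiply by $1-\delta_1$, and rename $(1-\delta_1)u$ and $(1-\delta_1)\kappa$ as $u$ and $\kappa$. This costs $O(\delta_1u^2N)$, which is absorbed when $\delta_1$ is small. ∎

### 4.3. The inequality at a vertex

For $\lambda\ge0$ put $z=e^{-\lambda}$, $\ell=1-z$, $\alpha=(1+j\ell)^{-1}$ and $\beta=(1-\rho\ell)^{-1}$. Let $\Phi(x,t)$ be a constant multiple of $z^{H_t(x)}\alpha^t\beta^x$.

Condition $Q$ on the heights of $\gamma_v$ up to $NW$. Under this conditional law put $S_n=Q(\Gamma\ge n)$, $q_n=S_{n+1}/S_n$ and $\pi_n=Q(\xi=1\mid\Gamma=n)$. For a function $F$ on the triangle define
$$\langle F\rangle_v=\mathbb E_Q\Big[\Phi(NW)\sum_{n\ge0}z^nS_nF(q_n,\pi_n)\Big].$$
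Write $\partial_t,\partial_x$ for forward differences. We have $\langle N\rangle_v=\alpha\,\mathbb E_Q\Phi(SW)$. The identities $1-z^\Gamma=\ell\sum_{n<\Gamma}z^n$ and $z^\xi=1-\ell\xi$ then give
$$\beta^{-1}\partial_x\langle N\rangle=-\ell\langle f\rangle,\qquad \alpha^{-1}\partial_t\langle N\rangle+V\beta^{-1}\partial_x\langle N\rangle=\ell\langle g\rangle.\tag{4.3}$$

**Proposition 4.3 (Weighted entropy inequality).** There are $c_v'\ge0$ with $\sum_vc_v'\le C\log(1/\mathbb P(E))$ such that, whenever $\lambda(\Gamma+1)\le c_0:=\log(1/\vartheta_1)$ holds $Q$-almost surely at $v$,
$$\alpha^{-1}\partial_t\langle A\rangle+\beta^{-1}\partial_x\langle B\rangle+\ell\langle G\rangle\le\|\Phi(NW)\|_{L^\infty(Q)}\,c'_v.\tag{4.4}$$
Terms at vertices outside the rectangle are read as zero.

*Proof.* Work under the conditional law above, and write $\mathrm{KL}$ for relative entropy with respect to $\mu$. For $m\ge1$ let
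$$\mathcal E_m=Q(M=m)\,\mathrm{kl}\big(Q(\xi=1|M=m)\,\|\,\rho_c\big),$$
and define $\mathcal E_m'$ in the same way with $\xi'$.

Fix $k\ge1$. Consider the partition into the points $(\Gamma,\xi)$ with $\Gamma<k$ and the set $\{\Gamma\ge k\}$. We compute its relative entropy in two ways, level by level and by first revealing $M\wedge k$:
$$\sum_{n<k}S_n(A+B)(q_n,\pi_n)=\mathrm{KL}(M\wedge k)+\sum_{m<k}\mathcal E_m+S_{k-1}G_0(q_{k-1},\pi_{k-1}).$$
By convexity, $\mathrm{KL}(\xi',M\wedge k)\le\mathrm{KL}(M\wedge k)+\sum_m\mathcal E_m'$.

Subtract, multiply by $\ell z^{k-1}$, and sum over $k$. Then add $\ell\sum z^nS_n(jA-\rho B)$ to both sides. With $\mathrm{Out}=\sum_k\ell z^{k-1}\mathrm{KL}(\xi',M\wedge k)$, the result is
$$\sum_nz^nS_n(\alpha^{-1}A+\beta^{-1}B)-\mathrm{Out}\ \ge\ \ell\sum_nz^nS_nG+\sum_m(z^m\mathcal E_m-\mathcal E_m').$$
Every mass that occurs has $z^m\ge\vartheta_1$. By Lemma 4.1, the negative part of the last sum has mean at most $Cc_v$.

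By the chain rule, $\mathrm{Out}$ is the conditional mean of the entropies of the output bits, with weight $1$ on $\xi'$ and weight $z^{n+\xi'}$ on the $n$th bit of $\Gamma'$. After multiplication by $\Phi(NW)$, these are exactly their weights in $\alpha^{-1}\langle A\rangle_{(x,t+1)}+\beta^{-1}\langle B\rangle_{(x+1,t)}$. Only the conditioning changes before these bits are used as inputs. The resulting errors are controlled by (4.2), and (4.1) completes the proof. ∎

## 5. Proof of Theorem 2.3

### 5.1. Energy estimates

Let $D$ be a large integer and $\zeta_0=u_1/D$. A *frame* consists of a horizon $T_*\le T$, a height scale $1/\lambda\le T^6$, a center $|x_0|\le T^6$ and a level $m_0$. Define
$$\tau=T_*+\frac1{\lambda\zeta_0},\qquad \zeta=\frac1{\lambda\tau}\le\zeta_0,\qquad L=\frac1{\lambda\sqrt\zeta},\qquad \mathcal N=L\zeta=(\lambda^3\tau)^{-1/2}.$$
We always assume that $\mathcal N$ exceeds a large constant. In this section,
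$$y=\frac{x-x_0-Vt}L,\qquad w=\frac1{\cosh2y},\qquad t_0=\lfloor T_*/2\rfloor.$$
Since $V\chi=j(1+j)$, we can normalize $\Phi$ so that
$$\log\Phi=\lambda h-m_0+O\big((1+|y|)/\mathcal N\big),\tag{5.1}$$
with a deterministic affine error.

Let $\mathcal U_t$ be the event that $\lambda h-m_0\le|y|/2$ and $\lambda(\Gamma+1)\le c_0$ throughout the rectangle up to time $t$. Put
$$[F]_t=\sum_xw\langle F\rangle_{(x,t)},\qquad X_t=\frac1L\sum_xw\Phi(x,t),\qquad X^-=\max_{t\le t_0}X_t,\qquad X^+=X_{T_*}.$$

**Lemma 5.1.** Let $t_0\le t_1\le T_*$, $E\subset\mathcal U_{t_1}$, and $\mathsf e=(1+\log(1/\mathbb P(E)))/\mathcal N$. Then
$$\max_{t_0\le t\le t_1}[A+\zeta N]_t+\lambda\sum_{t_0\le t<t_1}[G]_t\le C\mathcal N(\mathbb E_QX+\mathsf e)$$
holds with $X=X^-$. If $t_1=T_*$, it also holds with $X=X^+$.

*Proof.* Multiply (4.3) and (4.4) by $w(x,t+1)$ and sum by parts in $x$. The boundary terms are $O(e^{-T})$. We have $\partial_tw+V\partial_xw=O(w/L^2)$, and each of $\alpha,\beta,\ell/\lambda$ is $1+O(\lambda)$. So the derivatives of $w$ contribute to (4.4) at most
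$$CL^{-1}\big[\,|B-VA|+\lambda(A+B)\big]_t\le C\lambda[\zeta^{1/2}G^{3/4}+\zeta G^{1/2}]_t .$$
Fix a small $\delta$. By Lemma 4.2(i) and Young's inequality, for $D$ and $\mathcal N$ large,
$$\partial_t[A]\le\lambda[-(1-\delta)G+C_\delta\zeta^2N]_t+e_t,\qquad \big|\partial_t[N]-\lambda[g]_t\big|\le\lambda[\delta G+C\zeta N]_t+e_t,\tag{5.2}$$
where $\sum_te_t\le C\mathcal N\mathsf e$. The first identity in (4.3) also gives $|[f]_t|\le C\sqrt\zeta\,[N]_t+e_t$.

Let $\theta_t=\big((t+1/(\lambda\zeta_0))/\tau\big)^D$ and $u_t=(1-\theta_t/\theta_{t+1})/\lambda$. Then
$$cD\zeta\le u_t\le u_1,\qquad u_0=u_1-O(\lambda),\qquad |\partial_tu|\le C\lambda u_t^2/D,$$
where $u_1$ always denotes the constant of Lemma 4.2. Put
$$\mathcal I=\theta_0[N]_0+\lambda\sum_{t<t_0}\theta_tu_t^2[N]_t .$$

Lemma 4.2(i) gives $u_tA+\zeta|g|\le G/4+Cu_t^2N$. Hence $\theta_t[A+\zeta N]_t$ grows by at most $C\lambda\theta_tu_t^2[N]_t+Ce_t$ per step. Since $A\le CN$ and $\theta_{t_0}\ge c$, we get $[A+\zeta N]_{t_0}\le C(\mathcal I+\mathcal N\mathsf e)$. Applying Gronwall's inequality to
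$$\partial_t[A+\zeta N]\le-\tfrac\lambda2[G]_t+C\tau^{-1}[\zeta N]_t+Ce_t$$
bounds the left side of the lemma by $C(\mathcal I+\mathcal N\mathsf e)$. Finally, $\theta_0\le C\zeta$ and $\theta_tu_t^2\le C\zeta^2$, so $\mathcal I\le C\mathcal N\,\mathbb E_QX^-$.

For the second assertion let $\Psi_t=\theta_t[A-\kappa(u_t)N]_t$. By (5.2) and $[N]_{t+1}\le C[N]_t$,
$$\frac{\partial_t\Psi}{\theta_{t+1}}\le\lambda\Big[-(1-C\delta)G+u_tA-\kappa(u_t)(g+u_tN)+\big(C_\delta\zeta^2+Cu_t\zeta+Cu_t^2/D\big)N\Big]_t+Ce_t .$$
Choose $\delta$ small and then $D$ large. By Lemma 4.2(ii) and the bound on $[f]_t$, the right side is at most $-c\lambda u_t^2[N]_t+Ce_t$. Also $\Psi_0\le-\theta_0[N]_0$ and $\Psi_{T_*}\ge-C\zeta[N]_{T_*}$. Summing over $t$ gives $\mathcal I\le C\mathcal N(\mathbb E_QX^++\mathsf e)$. ∎

### 5.2. From averages to suprema

Call two faces *$\sigma$-close* if their $y$-coordinates differ by at most $\sigma$ and their times by at most $\sigma^3\tau$.

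**Proposition 5.2.** Fix $Y\ge1$ and $\delta\in(0,1]$. Outside an event of probability $C_{Y,\delta}e^{-\delta\mathcal N/2}$, the following hold for all faces $p=(x,t)$ and $p'$ with $|y|\le Y$ and times in $[t_0,T_*]$. The constant $C$ does not depend on $Y$ or $\delta$.

1. On $\mathcal U_t$, $\ w\Phi(p)\le C(X^-+\delta)$.
2. On $\mathcal U_{T_*}$, $\ w\Phi(p)\le C(X^++\delta)$.
3. On $\mathcal U_{T_*}$, $\ w(p)|\Phi(p)-\Phi(p')|\le C\sigma^{1/4}$ if $p,p'$ are $\sigma$-close and $\sqrt\zeta\le\sigma\le1$.

*Proof.* Take $E$ and $X$ as in Lemma 5.1, and put $\mathsf n=\langle N\rangle$ and $S=(\mathbb E_QX+\mathsf e)/w(p)$. Pinsker's inequality gives $f^2\le NA$, so $|\partial_x\mathsf n|\le C\lambda(\mathsf n\langle A\rangle)^{1/2}$. Note that $\lambda^2L\mathcal N=1$. Cauchy–Schwarz and Lemma 5.1 show that $\mathsf n\le CS$ near $p$, and then that $\mathsf n$ varies by at most $C\sqrt\sigma S$ over a distance $\sigma L$.

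Next average $\mathsf n$ against a smooth bump of width $\sigma L$ moving at speed $V$. In (4.3) use $|g|\le C(uN+G/u)$ with $u=\zeta/\sigma^2\le1$. Over $\sigma^3\tau$ steps the average changes by at most
$$CS\sigma^3\tau\Big(\lambda u+\frac\lambda{\sigma L}+\frac1{(\sigma L)^2}\Big)+\frac{C\mathcal NS}{\sigma Lu}\le C\sigma S .$$
Thus $|\mathbb E_Q(\Phi(p)-\Phi(p'))|\le C\sqrt\sigma S$ for $\sigma$-close faces with times in $[t_0,t_1]$.

Apply this with
$$E=\mathcal U_{t_1}\cap\{\pm w(p)(\Phi(p)-\Phi(p'))>C\sqrt\sigma(X+a)\}.$$
It gives $\mathbb P(E)\le e^{1-a\mathcal N}$. In the same way, $\mathbb P(\mathcal U_{t_1},\,w\Phi(p)>C(X+a))\le e^{1-a\mathcal N}$.

For each dyadic $\sigma\in[\sqrt\zeta,1]$ choose a net of $CY\sigma^{-4}$ faces such that every face is $\sigma$-close to a net point that is not later. At the last scale use all faces, of which there are at most $CY\mathcal N^2\sigma^{-5}$. Take a union bound, with $a=\delta\sigma^{-1/4}$, over $C\sigma$-close pairs from equal or consecutive nets. Summing along chains proves all three claims. For the first claim the chains run backward in time, and $t_1$ is the later time of each pair. ∎

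### 5.3. Height bounds when solitons are small

Let $\Omega(\bar\Gamma)$ be the event that all loads in the rectangle are at most $\bar\Gamma$. Write $L(k,T_*)$ and $\mathcal N(k,T_*)$ for the frame parameters when $1/\lambda=k$. For $b\ge1$,
$$\sqrt b\,L(k)\le L(bk)\le bL(k),\qquad \mathcal N(bk)\ge b\,\mathcal N(k),\qquad L\mathcal N=k^2.\tag{5.3}$$

**Proposition 5.3.** There are constants $K_0,\Lambda$ with the following property. Let $\bar\Gamma\ge1$, $T_0\le T$, $|x_0|\le T^4$ and
$$\max(K_0T^{1/3},\bar\Gamma T^{1/50})\le k\le T^3.$$
Put $L_0=2\Lambda L(k,T)$. On $\Omega(\bar\Gamma)$, outside an event of probability $Ce^{-ck^{3/2}/T^{1/2}}+Ce^{-cT^{1/4}}$:

(a) $h_t(x)\le k(1+|x-x_0-Vt|/L_0)$ throughout the rectangle up to time $T_0$;

(b) $h_t(x)\ge-Ck$ for $T_0/2\le t\le T_0$ and $|x-x_0-Vt|\le\sqrt{kT_0}$.

*Proof.* Let $T_n=\lfloor2^{-n}T_0\rfloor$ and $k_n=2^{-n/100}k$, stopping when $T_n=0$. Then $k_n\gg\bar\Gamma$, and
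$$\mathcal N_n:=\mathcal N(k_n,T_n)\ge c\min(2^{n/3}k^{3/2}T^{-1/2},\,T^{1/4}).$$
So $\sum_n2^{n/50}e^{-c\mathcal N_n}$ is bounded by the stated probability.

**Upper bound.** Let $\mathcal V_n$ be statement (a) with $k_n,T_n$ in place of $k,T_0$ and the same $L_0$. It holds when $T_n=0$. We bound the probability of $\mathcal V_{n+1}\setminus\mathcal V_n$.

Place centers $x_0+x_i$ at spacing $L(k_n/\Lambda,T_n)$. Since $h\le CT^4$ on $\Omega(\bar\Gamma)$, only $|x_i|\le T^5$ matter. At each center use the frame
$$T_*=T_n,\qquad \frac1\lambda=\frac{k_n}{\Lambda}\Big(1+\frac{|x_i|}{L_0}\Big),\qquad m_0=\Lambda+1.$$
By (5.3), $\lambda$ times the barrier in $\mathcal V_n$ is within $|y|/2$ of $\Lambda$.

On $\mathcal V_{n+1}\setminus\mathcal V_n$ the barrier is first crossed at a time $t>T_{n+1}$, at a face $p$ with $|y|\le1$ in one of these frames. In that frame $\mathcal U_t$ holds and $w\Phi(p)\ge c$. On the other hand, $\mathcal V_{n+1}$ gives $X^-\le C\exp(-(1-2^{-1/100})\Lambda)$. For $\Lambda$ large and $\delta$ small, this contradicts Proposition 5.2(1). By (5.3), the exceptional probabilities sum over the centers to at most $C2^{n/50}e^{-c\mathcal N_n}$. So we may assume every $\mathcal V_n$, which includes (a).

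**Lower bound.** Let frame $n$ have horizon $T_n$, scale $k_n$, center $x_0$ and level $1$. Its event $\mathcal U_{T_n}$ follows from $\mathcal V_n$. For a large constant $a$, we claim that in every frame $n$,
$$h_{T_n}(x)/k_n-2|y|\ge-a\quad\text{for some }x.\tag{5.4}$$
This is clear when $T_n=0$. Suppose it holds for $n+1$. Both $k_n/k_{n+1}$ and the ratio of the lengths $L$ are at least $2^{1/100}$. So, in frame $n$, the same face satisfies $h/k_n-2|y|\ge-2^{-1/100}a$. By $\mathcal V_n$ it has $|y|\le a+1$.

Proposition 5.2(2) with $\delta=e^{-a}$ now gives
$$c\exp(-2^{-1/100}a)\le X^++e^{-a}.$$
If (5.4) failed for $n$, then (5.1) and $\mathcal V_n$ would give $X^+\le Cae^{-a}$, provided $K_0$ is so large that $\mathcal N_n\ge a$. This is impossible for large $a$, which proves (5.4).

The argument applies with any time $t\le T_0$ in place of $T_0$. It gives a face at time $t$ with $h\ge-ak$, within $(a+1)L(k,T_0)$ of the center line. Fix a small $\sigma$ and do this for $O(\sigma^{-3})$ evenly spaced times in $[T_0/2,T_0]$.

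Take the frame with horizon $T_0$, scale $(3a/\sigma)^2k$ and level $1$. Its event $\mathcal U_{T_0}$ follows from (a). If it has $\zeta>\sigma^2$, then $k\ge cT_0$, and (b) follows from $h_t\ge-C_0-jt$. Otherwise every face in (b) is $\sigma$-close to one of the high faces just found, where $\Phi\ge e^{-3}$. Proposition 5.2(3) then gives (b). ∎

### 5.4. Solitons are small

**Lemma 5.4.** Let $R,\Lambda\ge1$ and $\mathsf g(x)=1+|x|/R$. Outside an event of probability $CTR^2e^{-\Lambda}$, the following holds for all $t\le T$ and $W\in[\Lambda,cR]$. If $|h|\le W\mathsf g$ on $\mathbb Z$ up to time $t$, then $\Gamma\le C_1\sqrt{\Lambda W}\,\mathsf g$ on $\mathbb Z$ up to time $t$.

*Proof.* Write
$$\sum_{y<i\le x}\iota_t(i)=(1-\vartheta)\big(h_t(y)-h_t(x)-(\rho_c-\rho)(x-y)\big)+Z_t(y,x).\tag{5.5}$$
Given $\eta_t$, the term $Z_t$ is a centered sum of independent variables. By Hoeffding's inequality, outside the stated event we have $Z_t(y,x)^2\le\Lambda(\mathsf g(x)+\mathsf g(y))(x-y)$ for all $y<x$ and $t\le T$.

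Let $y$ attain the supremum defining $\Gamma_t(x)$. Since $\Gamma_t(x)\ge0$, (5.5) gives $x-y\le CW\mathsf g(x)$, and hence $\mathsf g(y)\le(1+Cc)\mathsf g(x)$. Subtract (5.5) at times $t$ and $t-1$, and use $\sum_{y<i\le x}\iota_{t-1}(i)\le\Gamma_{t-1}(x)-\Gamma_{t-1}(y)$. This gives
$$\Gamma_t(x)\le\vartheta\big(\Gamma_{t-1}(x)-\Gamma_{t-1}(y)\big)+|Z_t(y,x)|+|Z_{t-1}(y,x)|.$$
The last two terms are at most $C\sqrt{\Lambda W}\,\mathsf g(x)$. Since $|\vartheta|<1$, induction on $t$ proves the claim when $c$ is small and $C_1$ is large. Flatness gives the case $t=0$. ∎

*Proof of Theorem 2.3.* Take $W=CT^2\Lambda$ in Lemma 5.4. Since $h_{t+1}=h_t+\Gamma_t-j$, induction on $t$ shows that its hypothesis holds up to time $T$. With $R=W/c$ and varying $\Lambda$, this shows that every moment of $h_T(x)$ grows at most polynomially in $T$.

Now fix $\Lambda=T^{1/50}$, and discard events of probability $Ce^{-cT^{1/50}}$. The same induction with $R=T^{14}$ gives $\Omega(T^{1.1})$ and $|h|\le T^3(1+|x|/T^{14})$.

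Suppose $\Omega(T^b)$ is known for all flat data. Proposition 5.3, translation and a union bound give
$$|h|\le CT^{\max(b,1/3)+1/50}\qquad\text{for }|x|\le T^{14},\ t\le T.$$
Lemma 5.4 with $R=T^{10}$ then gives $\Omega(T^{b'})$, where $b'=\frac12\max(b,\frac13)+0.03$. Three rounds yield $\Omega(T^{1/5})$.

Proposition 5.3 now applies for all $k$ between $K_0T^{1/3}$ and $T$. This gives the tail bound, and with it the moment bounds. Tightness follows from Proposition 5.2(3) and (5.1). ∎

## 6. The first passage model

From now on $(y,s)$ denotes the rescaled position of a face, as in Section 2.

### 6.1. Scaling limit and localization

Under $\mathbb P^0$ the vertices carry independent Bernoulli$(\rho_c)$ weights $\omega_v$, and
$$H^0(NE)=\min\big(H^0(NW)+\omega_v,\ H^0(SE)\big).\tag{6.1}$$
We take the stationary solution, whose edges have law $\mu$ along every down-right path. Its additive constant is arbitrary, and $\mathfrak h^0$ denotes its rescaled height.

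Each update resamples the box from its $\mu$-law given the mass. The stationary field can therefore also be generated backward, by
$$H^0(SW)=\max\big(H^0(SE)-\omega_v^*,\ H^0(NW)\big)$$
with independent Bernoulli$(\rho_c)$ variables $\omega_v^*$.

Let $\mathsf T(p,q)$ be the least cost of an up-right path of faces from $p$ to $q$. The step from $NW$ to $NE$ costs $\omega_v$, and vertical steps are free. If $q-p=(x,t)$, put $\mathcal L_T(p;q)=(\rho x-jt-\mathsf T(p,q))/a_T$. We use two known results.

- **[DV, Theorem 1.7, for the Seppäläinen–Johansson model].** $\mathcal L_T\Rightarrow\mathcal L$, uniformly on compact subsets of $\{s<s'\}$.
- **[DOV, Corollary 10.7].** For $-1\le s<s'\le2$,
$$\Big|\mathcal L(y,s;y',s')+\frac{(y-y')^2}{s'-s}\Big|\le C_*\log^2(2+|y|+|y'|),\qquad \mathbb P(C_*>m)\le Ce^{-cm^{3/2}}.$$

**Lemma 6.1.** For large $Y$, with $\mathbb P^0$-probability at least $1-e^{-Y^2}-o(1)$ as $T\to\infty$, all faces $p,q$ in $\{|y|\le Y,\ 0\le s\le1\}$ satisfy
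$$\mathcal L_T(p;q)\le\frac{Y^2}{100}-\frac{(y_p-y_q)^2}2,\qquad |\mathfrak h^0(p)-\mathfrak h^0(q)|\le\frac{Y^2}{100}.$$

*Proof.* Let $p^-$ and $p^+$ have the same $y$-coordinate as $p$, at times $-1$ and $2$. The first bound follows from $\mathcal L_T(p;q)\le\mathcal L_T(p^-;q)-\mathcal L_T(p^-;p)$.

For the second, use
$$\mathfrak h^0(p^-)+\mathcal L_T(p^-;p)\le\mathfrak h^0(p)\le\mathfrak h^0(p^+)-\mathcal L_T(p;p^+).$$
Along each row $\mathfrak h^0$ is a random walk, so it remains to bound $\mathfrak h^0(0,2)-\mathfrak h^0(0,-1)$.

If an optimal path to $(0,2)$ leaves time $-1$ to the right of $Y_1$, path crossing gives
$$\mathfrak h^0(1,2)-\mathfrak h^0(0,2)\ge\mathcal L_T(Y_1,-1;1,2)-\mathcal L_T(Y_1,-1;0,2).$$
The left side is tight, while the right side is about $2Y_1/3$. Together with the mirror argument, this shows that the starting point is tight. The difference in question therefore converges to $\sup_z(\mathfrak B(z)+\mathcal L(z,-1;0,2))$ for a Brownian motion $\mathfrak B$, which has the required tails. ∎

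We record a consequence. On this event, take any solution of (6.1) whose rescaled oscillation in the window is at most $Y^2/100$. Then
$$\text{no optimal path ending in }|y|\le Y/2\text{ visits }|y|\ge Y-1.\tag{6.2}$$

### 6.2. Geodesics start from atypical environments

List the masses $M_k$ along an anti-diagonal of vertices from southeast to northwest. Let $X_k$ be minus the height of the $SE$ face of vertex $k$, so that $M_k=X_{k+1}-X_k$. One backward step is
$$X_k\longmapsto\min(X_k+\omega_k^*,X_{k+1}).\tag{6.3}$$
In other words, each nonempty site passes one ball to its left with probability $\rho_c$. The $M_k$ are independent with mean $\bar M=j+\rho$, and $\mathbb P^0(M_k=m)\asymp r^m$.

After $\tau$ steps, $X_i(\tau)=\min_k(X_k+\mathsf T_{k,i})$, where the passage times are independent of $M$. Let $\mathsf m_k(M)$ be the conditional expectation, given $M$, of the number of $i$ for which $k$ is the unique minimizer.

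Let $\bar a=\lfloor\frac15\log_2\tau\rfloor$. Call a scale $a\le\bar a$ *deep at $k$* if
$$X_{k+2^a}-X_k<\bar M2^a-K2^{a/2}.$$
This has probability tending to some $p_K>0$ as $a\to\infty$, and distant scales are asymptotically independent. By Chebyshev's inequality, any fixed set $S$ of scales contains $p_K|S|+o(\bar a)$ deep ones, in probability and uniformly in $S$. Let $\mathcal B_k$ be the typical event that at least $\frac34p_K\bar a$ scales are deep at $k$.

**Lemma 6.2.** For a large fixed $K$, $\ \mathbb E^0[\mathsf m_k\mathbf 1_{\mathcal B_k}]\to0$ as $\tau\to\infty$.

*Proof.* By translation invariance, the expectation is the probability that $X_0(\tau)$ has a unique minimizer $k_*$ and $\mathcal B_{k_*}$ holds.

We first locate $k_*$. Let $k_0=\lfloor\tau\,d\rho/d\bar M\rfloor$. Couple the masses monotonically with those of a stationary field $X^+$ of density $\rho+\tau^{-1/4}$, and set $X^+_{k_0}=X_{k_0}$. Stationary height differences have fluctuations $O(\sqrt\tau)$, and the means cancel to first order. Hence
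$$X^+_{k_*}-X_{k_*}\ge X_0^+(\tau)-X_0(\tau)=O_P(\sqrt\tau).$$
So $k_*\ge k_0-\tau^{0.8}$ with high probability. Lowering the density gives $k_*\le k_0+\tau^{0.8}$.

Next let $\mathsf T'_k=\min_i(\mathsf T_{k,i}+W_i)$, where $-W$ is an independent walk of stationary masses at density $\rho-\tau^{-1/10}$. This is the mirror image of (6.3), so $-\mathsf T'$ is a walk of the same kind. Its optimal paths have displacement at least $k_0+c\tau^{0.9}$ with high probability, by the previous paragraph. Those starting from $k\le k_0+2\tau^{0.8}$ therefore end at sites $i\le0$. In this range, path crossing gives
$$\mathsf T_{k+l,0}-\mathsf T_{k,0}\le\mathsf T'_{k+l}-\mathsf T'_k .$$

For fixed $k$ and $S$, the sum $\sum_{a\in S}2^{-a/2}(\mathsf T'_{k+2^a}-\mathsf T'_k+\bar M2^a)$ is a linear form in independent masses. Its coefficients are bounded, and both its mean and the sum of their squares are $O(\bar a)$. It therefore exceeds $K\bar a/2$ with probability at most $e^{(C-cK)\bar a}$. Take a union bound over $k$ and $S$. With high probability, for every $|k-k_0|\le\tau^{0.8}$ the set
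$$S_k=\{a:\ \mathsf T_{k+2^a,0}-\mathsf T_{k,0}\le-\bar M2^a+K2^{a/2}\}$$
has at least $\bar a/2$ elements.

Condition on the passage times. If $k_*=k$, no scale in $S_k$ is deep at $k$. The event that $\frac34p_K\bar a$ scales outside $S_k$ are deep has probability $o(1)$ and is decreasing in $M_k,M_{k+1},\dots$. The event $\{k_*=k\}$ is increasing in these variables. Apply Harris' inequality and sum over $k$. ∎

### 6.3. Where dissipation occurs

Consider an $n\times n$ square of vertices, with the height at its northwest corner fixed. For a square-integrable function $\phi$ of its input path, put $\phi_\gamma=\mathbb E^0[\phi\mid H^0|_\gamma]$. This is the evolution of the density $\phi$ under (6.1).

Let $\mathsf a_v$ be $\sqrt{\rho_c(1-\rho_c)}$ times the difference between the values of $\phi_{\gamma_v}$ at $\xi=1$ and $\xi=0$, with all heights except $SW$ fixed. Put $\mathsf a_v=0$ if $M=0$. Then
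$$\|\mathsf a\|^2:=\sum_v\mathbb E^0\mathsf a_v^2=\|\phi_{\rm in}\|_2^2-\|\phi_{\rm out}\|_2^2 .$$

Divide the square into $m\times m$ squares. Update these one at a time, anti-diagonal by anti-diagonal, in any admissible order within each. For a small square $b$, let $\gamma_b$ be the path just before its update, and let $\Omega_b$ be the heights of $\gamma_b$ that stay frozen during it. The *near edges* are the $7m$ edges of $\gamma_b$ on each side of the southwest corner of $b$.

**Lemma 6.3.** For all $m\ge1$ and $\delta>0$ there are a multiple $n$ of $m$ and $\Omega_b$-measurable events $\mathcal G_b$ such that:

(a) for every $\phi$, $\ \sum_b\sum_{v\in b}\mathbb E^0[\mathbf 1_{\mathcal G_b}\mathsf a_v^2]\le\delta^2\|\mathsf a\|^2$;

(b) $\mathbb P^0(\mathcal G_b)\ge1-\delta$ for all but a fraction $\delta$ of the squares $b$;

(c) given the near edges, $\mathcal G_b$ is increasing in the other heights, measured relative to $b$.

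*Proof.* Fix a large $\tau$. Set $\mathcal G_b=\emptyset$ for squares within $10(\tau+m)$ of the boundary. Their fraction is small when $n$, chosen last, is large.

**Step 1: a gradient bound.** Let $\phi_d$ be $\phi_\gamma$ on the path $\Lambda_d$ that follows the $d$th anti-diagonal of vertices. It depends on that anti-diagonal only through its masses. Put
$$\partial_k\phi_d(M)=\phi_d(M+e_{k-1})-\phi_d(M+e_k).$$
Run (6.3) for $\tau$ steps from $M$ and from each $M+e_k$, with the same noise. The results differ by one ball, at a position $P_k$ that is nondecreasing in $k$. Counting the heights that differ shows that $\mathbb E^0[P_k-P_{k-1}|M]=\mathsf m_k(M+e_k)$. Also,
$$\partial_k\phi_d=\mathbb E^0\Big[\sum_{P_{k-1}<i\le P_k}\partial_i\phi_{d-\tau}\ \Big|\ H^0|_{\Lambda_d}\Big].$$
The intervals $(P_{k-1},P_k]$ are disjoint, and the configuration without the extra ball is stationary. So Cauchy–Schwarz gives, away from the boundary,
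$$\sum_k\mathbb E^0\frac{|\partial_k\phi_d|^2}{\mathsf m_k(M+e_k)}\le\sum_i\|\partial_i\phi_{d-\tau}\|_2^2.$$

We claim also that $\sum_k\|\partial_k\phi_d\|_2^2\le C(\|\phi_{d-1}\|_2^2-\|\phi_d\|_2^2)$. Let $\phi^{(i)}$ be the conditional expectation of $\phi_{d-1}$ given $\Lambda_d$ and the numbers $\xi_{i-1},\xi_i,\xi_{i+1}$ of balls passed in one backward step. The formula above with $\tau=1$ gives
$$\|\partial_k\phi_d\|_2\le\sum_{i=k-1,k}\|\partial_i\phi^{(i)}\|_2.$$
On $\{M_i\ge1\}$, switching $\xi_i$ changes $\phi^{(i)}$ by $\partial_i\phi^{(i)}$. The two masses at which this difference is evaluated have weights comparable to $r^{m+m'}$, as in equilibrium. Hence $\|\partial_i\phi^{(i)}\|_2^2\le C\,\mathbb E^0\mathrm{Var}(\phi^{(i)}|\Lambda_d)$. Given $\Lambda_d$, the $\xi_i$ are independent. By the Hoeffding decomposition these variances sum to at most $3\,\mathrm{Var}(\phi_{d-1}|\Lambda_d)$, which proves the claim.

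Summing over $d$, we obtain
$$\sum_{d,k}\mathbb E^0\frac{|\partial_k\phi_d|^2}{\mathsf m_k(M+e_k)}\le C\|\mathsf a\|^2.\tag{6.4}$$

**Step 2: the events.** Let $\Lambda_d$ be the last such path below $\gamma_b$. It is reached from $\gamma_b$ in at most $2m$ backward steps. Let $I$ be the set of its vertices within $4m$ diagonals of the southwest corner of $b$.

Let $\mathcal C$ be the finite set of configurations on $\Lambda_d$ obtained by redistributing the mass in $I$. It is determined by $\Omega_b$ and the backward noise. It is connected by the moves $M+e_k\leftrightarrow M+e_{k-1}$. For such a move $\mathsf f$, write $\partial_{\mathsf f}\phi_d=\partial_k\phi_d(M)$ and $\mathsf m_{\mathsf f}=\mathsf m_k(M+e_k)$. Let $\mathsf M_b$ be the total mass of the near edges, and define
$$\mathcal G_b=\Big\{\mathsf M_b\le K_1,\ \ \mathbb E^0\Big[\sum_{\mathsf f\text{ in }\mathcal C}\mathsf m_{\mathsf f}\Big|\Omega_b\Big]\le\delta'\Big\}.$$

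Given $\Omega_b$, the oscillation of $\phi_{\gamma_b}$ is at most $\mathbb E^0[\sum_{\mathsf f}|\partial_{\mathsf f}\phi_d|\,|\,\Omega_b]$. Thus, on $\mathcal G_b$,
$$\sum_{v\in b}\mathbb E^0[\mathsf a_v^2|\Omega_b]\le\mathrm{Var}(\phi_{\gamma_b}|\Omega_b)\le\delta'\,\mathbb E^0\Big[\sum_{\mathsf f}\frac{|\partial_{\mathsf f}\phi_d|^2}{\mathsf m_{\mathsf f}}\Big|\Omega_b\Big].$$
The mass in $I$ is at most $\mathsf M_b$, so the configurations in $\mathcal C$ have comparable probabilities. By (6.4), the left side of (a) is at most $C(m,K_1)\delta'\|\mathsf a\|^2$. Choose $K_1$ so that $\mathbb P^0(\mathsf M_b>K_1)\le\delta/2$, and then $\delta'$ so that (a) holds.

Each height on $\Lambda_d$ lies between two heights of $\gamma_b$ at distance $O(m)$. Apply the law of large numbers for deep scales to these bounds. Outside an $\Omega_b$-event whose probability vanishes as $\tau\to\infty$, the condition $\mathsf M_b\le K_1$ then implies $\mathcal B_k$ for every $k\in I$, every backward noise and every configuration in $\mathcal C$. Lemma 6.2 and Markov's inequality give (b) for large $\tau$.

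Finally, the near edges and the backward noise determine the heights at the ends of $I$. Raising the other heights of $H^0$ raises those on $\Lambda_d$ outside $I$. This can only decrease each $\mathsf m_{\mathsf f}$, which proves (c). ∎

### 6.4. Where passage times are sensitive

**Lemma 6.4.** Let $S$ be a walk in $\mathbb C$ started at $z$. Suppose its steps are independent and centered, have covariance matrices $\sigma_i^2I$ with $\sigma_i\ge c$, and have uniformly exponential tails. Then $S$ stays in $\{|\arg|\le\pi/3\}$ for $n$ steps with probability at most $C(1+|z|)^{3/2}n^{-3/4}$.

*Proof.* Translate the walk and the cone to the right by a large constant. We may assume $|z|\le\sqrt n$. On the right half-plane let
$$U(z)=\big(\mathrm{Re}\,z^{3/2}+|z|\cos(\tfrac54\arg z)\big)_+,$$
and extend $U$ by reflection. Within distance $c|z|^{1/2}$ of a point $z$ of the cone, $U$ is positive, $\Delta U\le-c/|z|$, and the third derivatives are $O(|z|^{-3/2})$. So $U(S)$ is a supermartingale until the exit time.

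Stop at the first time $\sigma$ at which $S$ exits, reaches modulus $\sqrt n$, or completes $n$ steps. The mean of $|S|^2+3\,\mathrm{Re}\,S^2$ grows by at least $c$ per step, and $|z|^2+3\,\mathrm{Re}\,z^2\le C|z|^{1/2}U(z)$ everywhere. Overshoots beyond $2\sqrt n$ are exponentially unlikely. Hence $\mathbb E\sigma\le Cn^{1/4}|z|^{3/2}$. The survival probability is at most $(\mathbb E\sigma+\mathbb E|S_\sigma|^2)/n$, which gives the claim. ∎

A *hierarchy* consists of sizes $1=m_0<m_1<\dots<m_N$, obtained by applying Lemma 6.3 repeatedly with parameters $\delta_0,\dots,\delta_{N-1}$, together with a mass bound $M_*$. We update the $m_N$-squares by anti-diagonals, and proceed in the same way inside each square at every level.

A vertex is *regular* if its $m_N$-square has mass at most $M_*$ and $\mathcal G_b$ holds for each of the $N$ smaller squares $b$ containing it.

Fix $0<s_1<s_2<1$. Let $\gamma_1,\gamma_2$ be staircases between consecutive anti-diagonals of $m_N$-squares, passing within bounded distance of the faces with rescaled positions $(0,s_1)$ and $(0,s_2)$. On compact sets they converge to the lines $s=s_1$ and $s=s_2$. Take finitely many $q_i\in\gamma_2$ with $q_i\to(y_i,s_2)$, and a bounded Lipschitz function $\psi$. Put
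$$\mathcal X=\psi\big((\mathfrak h^0(q_i))_i\big).$$
Let $\nabla_v$ be the change in the conditional expectation of $\mathcal X$, given $H^0|_{\gamma_1}$ and the weights up to $v$, when $\omega_v$ is switched from $0$ to $1$. Note that $|\nabla_v|\le CT^{-1/3}$.

**Proposition 6.5.** For all $N,Y,\delta$ there is a hierarchy with $\delta_i\le\delta$ such that, for all large $T$,
$$\mathbb P^0\Big(\sum_{v\text{ not regular},\ |y|\le Y}\nabla_v^2>\delta\Big)\le\delta .$$

*Proof.* **Step 1: stationary endpoints.** By orthogonality of martingale differences, we may replace $\mathcal X$ by a close approximation in $L^2$.

Let $\hat H$ be the solution of (6.1) that uses only the initial heights on $\gamma_1\cap\{|y|\le Y_1\}$. By (6.2), for $Y_1$ large, $\hat H=H^0$ on $\{|y|\le Y+C\}$ and at the $q_i$ with probability close to one.

Let $-Z_i$ be independent $\mu$-walks on $\gamma_2$ with $Z_i(q_i)=0$. Extend $Z_i$ backward as the least value of the passage cost to $\gamma_2$ plus the terminal value. Then $-Z_i$ obeys the backward recursion, so its edges have law $\mu$ along every down-right path. Put
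$$\hat H_i=\min_{p\in\gamma_1,\ |y|\le Y_1}\big(H^0(p)+Z_i(p)\big).$$

Let $\mathcal W$ be the event that each $Z_i$, centered and rescaled on $\gamma_2$, is within $1/K$ of $K|y-y_i|$ for $|y-y_i|\le1$. Its probability has a positive limit. The optimal endpoints on $\gamma_2$ are tight, by (6.2) applied to the backward fields. So, given $\mathcal W$, the rescaled $\hat H_i$ converges to the corresponding variational problem for $\mathcal L$. As $K\to\infty$, the optimal endpoint in that problem tends to $y_i$.

Define $\hat{\mathcal X}$ by replacing $H^0(q_i)$ with $\hat H_i$ and averaging over the terminal walks given $\mathcal W$. For $Y_1$ and then $K$ large, $\limsup_T\|\hat{\mathcal X}-\mathcal X\|_2$ is as small as we wish. These choices do not depend on the hierarchy.

**Step 2: pivotal vertices.** Suppose that switching $\omega_v$ changes $\hat H_i$. Then at $\omega_v=0$ we have $\hat H_i=\hat H(NW)+Z_i(NE)$. A diagonal step costs at most one, so
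$$\hat H(p)+Z_i(p+(1,1))\ge\hat H(NW)+Z_i(NE)-1\qquad(p\in\gamma_v).\tag{6.5}$$
We omit the last $O(m_N)$ layers, where this is undefined. An optimal path has $O(m_N)$ vertices there, so their contribution is $O(m_NT^{-2/3})$.

Let $\mathsf p_v$ be the probability, given $H^0|_{\gamma_v}$, that (6.5) holds with $H^0$ in place of $\hat H$ for all $p$ within $T^{2/3}$ steps of $v$. Here $-Z_i$ is an independent, unconditioned $\mu$-walk. The event that $\hat H=H^0$ on this part of $\gamma_v$ is determined by the past of $v$. On that event,
$$|\hat\nabla_v|\le C_KT^{-1/3}\mathsf p_v.$$

Express $\mathsf p_v^2$ using two independent copies of $Z_i$. On each side of $v$, the two sums in (6.5) form a centered planar walk whose coordinates have correlation $1/2$. After the covariance is normalized, the quadrant becomes a cone of angle $2\pi/3$. Condition on a fixed number $k$ of edges around $v$, with total mass $\mathsf M$. The two sides are then independent, so Lemma 6.4 gives
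$$\mathbb E^0[\mathsf p_v^2\mid\text{these edges}]\le C(k+\mathsf M)^3/T.\tag{6.6}$$
In particular, $\mathbb E^0\mathsf p_v^2\le C/T$ uniformly in the hierarchy.

**Step 3: choice of the hierarchy.** Let $b$ be the $m_i$-square containing $v$. Given the edges of $\gamma_v$ in the near range of $b$, both $\mathsf p_v$ and $\mathcal G_b$ are increasing in the other heights. Harris' inequality and (6.6) give
$$\mathbb E^0[\mathsf p_v^2\mathbf 1_{\mathcal G_b^c}]\le CT^{-1}\,\mathbb E^0[(m_i+\mathsf M_b)^3\mathbf 1_{\mathcal G_b^c}]\le C(m_i)\,T^{-1}\,\mathbb P^0(\mathcal G_b^c)^{1/2}.$$
There are $O(YT^{5/3})$ vertices in the sum. By Lemma 6.3(b), failures at level $i$ contribute at most $C(K,Y,m_i)\sqrt{\delta_i}$ in expectation. Choose $\delta_i$ after $m_i$, and hence $m_{i+1}$, to make this small. Finally choose $M_*$ by applying (6.6) to the $m_N$-square. Markov's inequality completes the proof. ∎

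## 7. Proof of Theorem 2.1

By Theorem 2.3 we may work along a subsequence on which $\mathfrak h_T\Rightarrow\mathfrak h$. By scaling it suffices to identify $\mathfrak h$ for $s<1$. Keep $s_1,s_2,y_i,\psi$ as above.

Let $E_0$ be the event that $\mathfrak h_T$, restricted to a compact subset of $\{s<s_1\}$, lies in a given continuity set of positive limiting probability. We will show that, in the limit,
$$\mathbb E\big[\psi((\mathfrak h(y_i,s_2))_i)\mid E_0\big]=\mathbb E\Big[\psi\Big(\big(\sup_z\{\mathfrak h(z,s_1)+\mathcal L(z,s_1;y_i,s_2)\}\big)_i\Big)\Big|E_0\Big],\tag{7.1}$$
where $\mathcal L$ is independent of $\mathfrak h$. Constants may now depend on these fixed data.

Fix a large $Y$. Choose $N$ with $|\vartheta|^N\le Y^{-10}$, and take the hierarchy of Proposition 6.5 with $\delta=e^{-Y^2}$. We update SBBS in this order. We let $T\to\infty$ first and then $Y\to\infty$.

### 7.1. Step 1: bounded entropy production

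Apply Proposition 5.3 with $k=T^{1/3}\log Y$ at $O(Y)$ centers and finitely many dyadic horizons, covering $\{|y|\le Y+1,\ s_1/2\le s\le1\}$. Let $E$ be the intersection of $E_0$, $\Omega(T^{1/5})$ and all the resulting events. Then $\mathbb P(E|E_0)\ge1-Y^{-10}$.

Put $Q=\mathbb P(\cdot|E)$. Since $E_0$ is determined before $\gamma_1$,
$$\sum_vc_v\le C,\qquad \sum_{v\text{ after }\gamma_1}c_v\le CY^{-10}.\tag{7.2}$$

Write $\langle\cdot\rangle^0$ for the bracket with $\lambda=0$ and $\Phi=1$. In each frame of scale $k$, the weights $w\Phi z^n$ are bounded below under $Q$ on the part of the region that the frame covers. Lemma 5.1 gives, with sums over the region,
$$\sum\langle G\rangle^0\le CY(\log Y)^3T^{1/3},\qquad \sum\langle1\rangle^0\le CYT^{5/3}.\tag{7.3}$$

Let $\varphi\in[0,1]$ be a smooth function of $(y,s)$, supported in the region, that equals one near $[-Y,Y]\times[s_1,s_2]$. Let $\mathsf K_\gamma(e)$ be the mean total entropy of the bits of the edge $e$ on the path $\gamma$. Consider
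$$\sum_{e\in\gamma}\varphi(e)\mathsf K_\gamma(e),$$
where $\varphi(e)$ is evaluated at the vertex that produces $e$. This sum starts at zero.

When $v$ is updated, first change the weights of its two inputs to $\varphi(v)$. Since $\partial_t\varphi+V\partial_x\varphi=O(1/T)$, this adds at most
$$C\langle T^{-2/3}|B-VA|+T^{-1}(A+B)\rangle_v^0.$$
By Lemma 4.2(i), Hölder's inequality and (7.3), these terms sum to at most $CY(\log Y)^3$.

The update then decreases the entropy of the two edges at $v$, and that of each later edge, up to errors totalling $Cc_v$. This follows from Lemma 4.1 and (4.2). Hence the entropy of the edges of $\gamma_1$ with $|y|\le Y$, and the total of all the weighted decreases, are at most $CY(\log Y)^3$.

Call $v$ *controlled* if it lies between $\gamma_1$ and $\gamma_2$ and all its faces have $|y|\le Y$. Define $u_v,u_v^*$ as in Lemma 4.1, conditioning on all heights of $\gamma_v$ with $y\le Y$ except $SW$. By the chain rule, the total decrease caused by $v$ on this part of the path is
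$$\mathbb E_Q\big[\mathrm{kl}(\rho_c+u_v^*\|\rho_c)-\mathrm{kl}(\rho_c+u_v\|\rho_c)\big].$$
Lemma 4.1 now gives, for large $Y$,
$$\sum_{e\in\gamma_1,\ |y|\le Y}\mathsf K_{\gamma_1}(e)+\sum_{v\text{ controlled}}\mathbb E_Q[u_v^2+u_v^{*2}]\le Y^{3/2}.\tag{7.4}$$

### 7.2. Step 2: first passage percolation with biased weights

We build a Markov chain $\tilde H$ on the parts of the successive paths with $y\le Y$. It starts on $\gamma_1$ with the $Q$-law.

- At a controlled vertex, sample $\omega_v$ with mean $\rho_c+u_v$, evaluated at the current state, and apply (6.1).
- At any other vertex, use the $Q$-transition kernel between the two restricted paths.

By induction, $\tilde H$ has the same law on each restricted path as $H$ has under $Q$. In particular, its rescaled height is $O(\log Y)$ in the window.

Extend $\tilde H|_{\gamma_1\cap\{|y|\le Y\}}$ along $\gamma_1$ by independent $\mu$-edges, and give the uncontrolled vertices fresh Bernoulli$(\rho_c)$ weights. Let $H^0$ be the solution of (6.1) with these data, and call the resulting law $\tilde Q$.

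Give the additive constant under $\mathbb P^0$ the law of the leftmost initial height in the window. By (7.4) and the chain rule, the $\tilde Q$-law of the initial data and weights has relative entropy at most $CY^{3/2}$ with respect to $\mathbb P^0$. By the entropy inequality,
$$\mathbb P^0(\mathcal C)\le Ce^{-cY^2}\quad\Longrightarrow\quad\tilde Q(\mathcal C)=O(Y^{-1/2}).\tag{7.5}$$

Consequently, the following hold with $\tilde Q$-probability $1-O(Y^{-1/2})$.

1. $\tilde H=H^0$ on $\{|y|\le Y/2\}$. By (6.2), optimal paths of both fields use only their common initial heights and weights.
2. $\sum_v\nabla_v^2\le Y^2$. The predictable variation of a bounded $\mathbb P^0$-martingale has exponential tails.
3. The sum of $\nabla_v^2$ over vertices that are not regular for $H^0$, or have $|y|>Y/3$, is at most $Y^{-4}$.

For the irregular vertices in item 3, use Proposition 6.5. For the others, apply (6.2) with $Y/3$. It shows that $\mathcal X$ is within $Ce^{-cY^2}$ in $L^2(\mathbb P^0)$ of a function that does not depend on their weights.

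### 7.3. Step 3: the bias is small at regular vertices

Take an $m_N$-square inside $\{|y|\le Y/2\}$. Condition $Q$ on the heights with $y\le Y$ that stay frozen during its update, and suppose its mass is at most $M_*$. Let $\phi_\gamma$ be the densities of the successive path laws in the square, with respect to $\mu$ conditioned on that mass.

Call the square *quiet* if the conditional mean of $\sum(u_v^2+u_v^{*2})$ over its vertices is at most a small $\delta_*$. If this mean is zero, the joint law of the boxes and loads is unchanged by each update. It is then invariant under resampling any box against any load, so $\phi_\gamma\equiv1$. By compactness we can choose $\delta_*$, depending only on the hierarchy, so that $\frac12\le\phi_\gamma\le2$ in quiet squares.

By (7.4), the expected number of squares that are not quiet is bounded in $T$. Since $|\nabla_v|\le CT^{-1/3}$, their contribution to $\sum|u_v\nabla_v|$ tends to zero.

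In a quiet square, define $\mathsf a_v$ from the input density at $v$ as in Section 6.3. Define $\mathsf b_v$ in the same way from the output density, and put $\mathsf c=\mathsf b-\vartheta\mathsf a$. Then $(\mathsf a_v,\mathsf b_v)$ equals $(u_v^*,u_v)$ times a common factor that is bounded above and below. Let $\chi_i(v)$ be the indicator that the events $\mathcal G_b$ hold at levels $i,\dots,N-1$, with $\chi_N=1$.

Consider one $m_{i+1}$-square and condition on its frozen heights, which determine $\chi_{i+1}$. Split $\phi=\phi^0+\phi^1$, where $\phi^0$ is the evolution of its input density under (6.1). Split $\mathsf a=\mathsf a^0+\mathsf a^1$ accordingly.

The part $\phi^1$ starts at zero. At $v$ its squared norm changes by $\|\mathsf b_v\|^2-\|\mathsf a_v^1\|^2$. Thus $\|\mathsf a^1\|\le\|\mathsf b\|$, and so $\|\mathsf a^0\|\le\|\mathsf a\|+\|\mathsf b\|$. Lemma 6.3(a) applies to $\mathsf a^0$. Summing over the $m_{i+1}$-squares gives
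$$\|\chi_i\mathsf b\|\le|\vartheta|\,\|\chi_i\mathsf a\|+\|\mathsf c\|\le|\vartheta|\,\|\chi_{i+1}\mathsf b\|+\delta(\|\mathsf a\|+\|\mathsf b\|)+\|\mathsf c\|.$$

Iterate over the $N$ levels, using $|\vartheta|<1$. By (7.2), (7.4) and Lemma 4.1,
$$\mathbb E_Q\sum_{v\text{ regular, in quiet squares}}u_v^2\le C(|\vartheta|^N+\delta)^2Y^{3/2}+CY^{-10}\le CY^{-10}.\tag{7.6}$$
Each summand in (7.4) and (7.6) depends on a single restricted path. Both bounds therefore hold for $\tilde H$ under $\tilde Q$.

### 7.4. Step 4: conclusion

Under $\tilde Q$, the $\mathbb P^0$-Doob martingale of $\mathcal X$ has predictable drift $u_v\nabla_v$ at controlled vertices and no drift elsewhere. We split the total drift into three parts. Regular vertices in squares that are not quiet contribute $o(1)$. For regular vertices with $|y|\le Y/3$ in quiet squares, use (7.6) and item 2. For the remaining vertices, use (7.4) and item 3. Item 1 identifies regularity for $\tilde H$ and $H^0$. By Markov's inequality and Cauchy–Schwarz, with probability $1-O(Y^{-1/2})$,
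$$\sum_v|u_v\nabla_v|\le(Y^{-4}\cdot Y^2)^{1/2}+(Y^2\cdot Y^{-4})^{1/2}+o(1)\le3/Y .$$
Stop the martingale before this sum would exceed $3/Y$. Since $\mathcal X$ is bounded,
$$\mathbb E_{\tilde Q}\mathcal X=\mathbb E_{\tilde Q}\,\mathbb E^0\big[\mathcal X\mid H^0|_{\gamma_1}\big]+O(Y^{-1/2}).\tag{7.7}$$

By item 1, the equality of marginals on $\gamma_2$, and tightness, the left side of (7.7) approaches the left side of (7.1), up to $O(Y^{-1/2})$.

On the right side, (6.2) and (7.5) let us restrict to paths that start in $\gamma_1\cap\{|y|\le Y\}$, with the same error. The initial heights there have the $Q$-law, and the weights are now unbiased and independent of them. The convergence $\mathcal L_T\Rightarrow\mathcal L$ gives the right side of (7.1) with the supremum over $|z|\le Y$. Letting $Y\to\infty$ proves (7.1).

The limit $\mathfrak h$ is continuous. So (7.1) says that it is a Markov process with the transition law of the KPZ fixed point. Theorem 2.3, applied at time $sT$ with a union bound over translates, shows that
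$$\sup_y\frac{|\mathfrak h(y,s)|}{1+|y|}\longrightarrow0\quad\text{in probability as }s\downarrow0.$$
Let $s_1\downarrow0$ in (7.1), using the continuity and parabolic decay of $\mathcal L$. This identifies $\mathfrak h$ with $\sup_z\mathcal L(z,0;\cdot,\cdot)$. Convergence of moments follows from Theorem 2.3. ∎
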